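\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
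\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fS}{\mathfrak{S}}

\title[Manin's conjecture for Hilbert schemes of points]{Manin's conjecture for Hilbert schemes of three, four and five points in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture over $\bQ$ for the Hilbert scheme of three points in $\bP^n$, for every $n\geq 3$ and every anticanonical height. The same asymptotic formula is proved for four points when $n\geq 3$ and for five points when $n \geq 4$.
\end{abstract}

\maketitle

\section{Introduction}
An algebraic point of degree $d$ in $\bP^n$, taken together with its conjugates, is a rational point of the Hilbert scheme
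\[
 V=\Hilb^d(\bP^n),
\]
which we give its reduced structure. For $d\leq 5$ this is an irreducible projective variety of dimension $dn$ \cite{CEVV}. When $n\geq 3$ the Hilbert scheme is smooth exactly for $d\leq 3$ \cite{Ch}. Let $L_k$ be the line bundle on $V$ whose fiber at a subscheme $Z$ is $\det H^0(Z,\sO_Z(k))$. In additive notation, the anticanonical class is
\[
 \sL=(n+1)L_1-3L_0,
\]
see Lemma \ref{geometry_lemma}. For $d=3$ it is ample when $n=3,4$, and it is big for all $n$.

An adelic metric on $\sL$ defines a height $\sH$ on $V(\bQ)$. It also defines a measure $\omega_v$ on $U(\bQ_v)$ at each place $v$, where $U\subset V$ is the smooth open set of reduced subschemes. The Tamagawa measure on $V(\bA)=\prod_v V(\bQ_v)$ is
\begin{equation}\label{tamagawa}
 \omega=\omega_\infty\times\prod_p\left(1-\frac1p\right)^2\omega_p.
\end{equation}
Manin's conjecture \cite{FMT}, \cite{BM}, in the form given by Peyre \cite{P95}, \cite{P03}, predicts that outside a thin set the number of rational points of height at most $B$ is asymptotic to $\alpha\,\omega(V(\bA))B\log B$. Here $\alpha$ is a rational number determined by the effective cone. See \cite{BT} for the conjecture on singular varieties.

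Schmidt \cite{S95} counted the quadratic points of $\bP^n$ of bounded Weil height. Gao \cite{Ga}, Widmer \cite{W} and Guignard \cite{Gu} counted points of degree $d$ when $n$ is large enough in terms of $d$. On a surface, the anticanonical class of the Hilbert scheme is pulled back from the symmetric power, so that Manin's conjecture is a question of this kind. Le Rudulier \cite{LR} proved it for two points on $\bP^2$ and on $\bP^1\times\bP^1$, and M\^anz\u{a}\c{t}eanu \cite{M} for two points on $\bP^2$ over function fields. Sawin \cite{Sa} used two points in $\bP^n$ to test Peyre's notion of freeness.

For $n\geq 3$ the conjecture is no longer a count by Weil height, because $\sH$ contains a negative power of the discriminant of the order generated by the point. We are not aware of an earlier case of it with $d\geq 3$ and $n\geq 3$.

Let $\sP\subset V(\bQ)$ be the set of reduced subschemes whose $d$ geometric points are linearly independent and are permuted by the Galois group through the full symmetric group $S_d$.

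\begin{theorem}\label{main_theorem}
Let $d\in\{3,4,5\}$ and $n\geq\max(3,d-1)$. The set $V(\bQ)\setminus\sP$ is thin. For every adelic metric on $\sL$ we have $0<\omega(V(\bA))<\infty$ and, as $B\to\infty$,
\[
 \#\{z\in\sP:\sH(z)\leq B\}\sim\frac{\omega(V(\bA))}{3(n+1)}\,B\log B.
\]
\end{theorem}

The constant is the one predicted by Peyre. Thus Theorem \ref{main_theorem} proves the conjecture for all of the smooth varieties $\Hilb^3(\bP^n)$, $n\geq3$, among them Fano varieties of dimensions $9$ and $12$. Some exceptional set is necessary. For instance, the triples on a fixed line form a copy of $\bP^3$ on which $\sL$ has degree $5-n$. The one pair with $3\leq d\leq 5$ and $n\geq3$ which the argument does not reach is $(d,n)=(5,3)$, where the points cannot be independent.

The proof also shows that the points equidistribute, and locates the fields over which they are defined. For $z\in\sP$ let $D(z)$ be the absolute discriminant of the degree $d$ field attached to $z$. We will see that $D(z)\ll\sH(z)^{2/3}$.

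\begin{theorem}\label{equidistribution_theorem}
In the setting of Theorem \ref{main_theorem}, let $f$ be a continuous function on $V(\bA)$ and let $0<\lambda\leq\frac23$. Then
\[
 \lim_{B\to\infty}\frac{1}{B\log B}\sum_{\substack{z\in\sP\\ \sH(z)\leq B,\ D(z)\leq B^\lambda}}f(z)=\frac{\lambda}{2(n+1)}\int_{V(\bA)}f\,d\omega.
\]
\end{theorem}

In particular, every range of $\log D(z)/\log B$ in $[0,\frac23]$ contributes to the main term.

\subsection{Discussion of method}
We count the points one field $K$ at a time. By Theorem \ref{equidistribution_theorem}, this calls for a version of Schanuel's theorem \cite{S79} which is valid almost from the first height at which independent points can exist. In place of a fundamental domain for the units, we average a fixed lattice point count over all ideal classes and over the norm one torus. The measure of the set of very skew lattices is then bounded by counting ideals of small norm. This device goes back to Hecke's integral formula, and is used to control escape of mass in \cite{ELMV}.

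The points which generate a small order, or which nearly collide at the real place, have a small height for their size and have to be bounded separately. For this we use Brakenhoff's bound for subrings, together with a lattice point estimate which holds for lattices of any shape (Lemma \ref{lattice_lemma}). Finally, we sum over $K$ with the theorems of Davenport--Heilbronn and Bhargava. The local masses in these theorems are exactly the factors needed to assemble the measures on $\bP^n(K\otimes\bQ_v)$ into $\omega_v$.

\subsection*{Notation and conventions}
Throughout, $d$ and $n$ are as in Theorem \ref{main_theorem}, and $m=n+1$. Implied constants may depend on $d$ and $n$. We write $\sF$ for the set of isomorphism classes of degree $d$ fields whose Galois closure has group $S_d$. For $K\in\sF$ put $D_K=|\Disc K|$ and $K_v=K\otimes\bQ_v$, and let $\sF(X)$ be the set of $K\in\sF$ with $D_K\leq X$. A field in $\sF$ has no non-trivial automorphism and no roots of unity other than $\pm1$. Hence the residue of $\zeta_K$ at $1$ is
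\begin{equation}\label{class_number_formula}
 \kappa_K=\frac{2^{r_1}(2\pi)^{r_2}h_K\Reg_K}{2\sqrt{D_K}}.
\end{equation}

The letter $A$ denotes an \'etale $\bQ_v$-algebra of degree $d$, and sums over $A$ are over isomorphism classes. The letter $\sigma$ runs over the $d$ homomorphisms $A\to\overline{\bQ}_v$. For $v=p$, the maximal order is $\sO_A$, its zeta function is $\zeta_A$, and Haar measure on $A$ gives $\sO_A$ volume $1$. For $v=\infty$ we use Lebesgue measure on $\bR$ and twice Lebesgue measure on $\bC$, so that $\sO_K$ has covolume $\sqrt{D_K}$. The mass of $A$ is
\[
 w(A)=\frac{|\Disc A|_p}{|\Aut A|}\quad(v=p),\qquad w(A)=\frac{1}{|\Aut A|}\quad(v=\infty).
\]
The norm $\|\cdot\|_v$ is the maximum norm for $v=p$ and the Euclidean norm for $v=\infty$.

\section{Heights and measures on the Hilbert scheme}
Let $\widetilde U\subset(\bP^n)^d$ be the set of tuples of distinct points, so that $U=\widetilde U/S_d$. Let $U^\circ\subset U$ be the open set on which the points are linearly independent. It is non-empty since $n\geq d-1$. A point of $V(\bQ)\setminus\sP$ either lies outside $U^\circ$, or lifts to a rational point of $\widetilde U/G$ for a proper subgroup $G<S_d$. Hence $V(\bQ)\setminus\sP$ is thin.

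Let $V'\subset V$ be the smooth open set of subschemes with at least $d-1$ distinct points. Its complement has codimension at least $2$. Indeed, going through the possible Hilbert functions shows that, for $r\leq5$, the subschemes of length $r$ supported at a given point form a family of dimension $(r-1)(n-1)$. Put $\delta=-L_0$ and $\sN=L_1-L_0$. The bundle $\sN$ is the norm of $\sO(1)$ from the universal family, and $L_k=L_0+k\sN$.

\begin{lemma}\label{geometry_lemma}
The restriction of $\sL$ to $V'$ is the anticanonical bundle. The classes $L_1$ and $\delta$ form a basis of the geometric Picard group of $V'$, and they generate the effective cone.
\end{lemma}

\begin{proof}
The pullback of $L_k$ to $\widetilde U$ is $\sO(k,\dots,k)\otimes\sgn$ as an $S_d$-equivariant bundle. Hence the pullback of $\sL=m\sN+(n-2)L_0$ is $\sO(m,\dots,m)\otimes\sgn^n$, which is the equivariant anticanonical bundle. This identifies $\sL$ with the anticanonical bundle on $U$.

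Near the irreducible divisor $E=V'\setminus U$, write the two colliding points in an affine chart as $c\pm t(1,u_2,\dots,u_n)$. Then $c$, $s=t^2$, $u$ and the remaining points are \'etale coordinates on $V'$. A local generator of $L_0$ pulls back to a unit times $t$, so that of $\sL$ pulls back to a unit times $t^{n-2}$. A local volume form on $(\bP^n)^d$ is a unit times $t^{n-2}\,ds\,du\,dc$, wedged with a volume form in the remaining points. Thus a local generator of the anticanonical bundle of $V'$ also pulls back to a unit times $t^{n-2}$, and the identification extends across $E$.

The complement of $\widetilde U$ in $(\bP^n)^d$ has codimension $n\geq2$. Hence, over $\overline{\bQ}$, the variety $U$ has only constant units, and $\Pic U\cong\bZ\oplus\bZ/2\bZ$ is generated by $\sN$ and $L_0$. The discriminant cuts out $E$, so $E$ has class $2\delta$. It follows that $\Pic V'$ has rank $2$ and is generated by $L_1$ and $\delta$.

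The class $2\delta$ is effective. So is $L_1$, because the $d\times d$ minors of the matrix of coordinates are sections of it. Conversely, a non-zero section of $a\sN-b\delta=aL_1+(a-b)\delta$ gives a polynomial of degree $a$ in each point which vanishes to order at least $b$ on the diagonals. This forces $a\geq0$ and $b\leq a$.
\end{proof}

Since $\sL=mL_1+3\delta$, Peyre's factor is
\[
 \alpha=\int_0^\infty\!\!\int_0^\infty e^{-my_1-3y_2}\,dy_1dy_2=\frac1{3m}.
\]
The Galois action on the Picard group is trivial. This accounts for the convergence factors in (\ref{tamagawa}) and for the absence of a cohomological factor in Theorem \ref{main_theorem}.

\subsection{A reference metric}
A subscheme of length $d$ imposes independent conditions on forms of degree $d-1$, over any field. Hence $L_{d-1}$ is the pullback of the Pl\"ucker bundle of a Grassmannian, and we give it the standard adelic metric. Give $\sN$ the norm of the standard metric on $\sO(1)$. Since
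\[
 \sL=\big(m-(d-1)(n-2)\big)\sN+(n-2)L_{d-1},
\]
this defines an adelic metric on $\sL$. We use this metric until the last step of the proof.

Let $\nu(x)$ be the vector of monomials of degree $d-1$ in $x=(x_0,\dots,x_n)$. For $x\in\bP^n(A)$ define
\[
 \iota_v(x)=\frac{\left\|\bigwedge_\sigma\nu(x^\sigma)\right\|_v}{\prod_\sigma\|x^\sigma\|_v^{d-1}}.
\]
This is non-zero exactly when the conjugates $x^\sigma$ are distinct. Sorting the points of $U(\bQ_v)$ by their coordinate algebras gives
\begin{equation}\label{local_decomposition}
 U(\bQ_v)=\bigsqcup_A\{x\in\bP^n(A):\iota_v(x)\neq0\}/\Aut A,
\end{equation}
and each $\Aut A$ acts freely. For $v=p$, the closure of such a point in $\bP^n_{\bZ_p}$ is $\Spec R_x$ for an order $R_x\subset\sO_A$. Put
\[
 i_p(x)=[\sO_A:R_x],\qquad i_\infty(x)=\iota_\infty(x)^{-1}.
\]

In the same way, $\sP$ is the disjoint union over $K\in\sF$ of the sets
\[
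 \sP_K=\{x\in\bP^n(K):x_0,\dots,x_n\text{ span }K\text{ over }\bQ\}.
\]
The closure of $x\in\sP_K$ in $\bP^n_\bZ$ is the spectrum of an order $R_x\subset\sO_K$ of index $M(x)=\prod_pi_p(x)$. Both locally and globally, the module $xR_x=\sum_jx_jR_x$ is invertible, since it is the restriction of $\sO(1)$. The Weil height relative to $K$ is
\[
 H(x)=\frac{P(x)}{N(x\sO_K)},\qquad P(x)=\prod_\sigma\|x^\sigma\|_\infty.
\]

Let $\mu_A$ be the measure on $\bP^n(A)$ which is given in the chart $x=(1,y)$, $y\in A^n$, by $\prod_\sigma\|(1,y^\sigma)\|_v^{-m}dy$. Put $\mu_A^*=\mu_A$ for $v=\infty$, and $\mu_A^*=\zeta_A(1)^{-1}\mu_A$ for $v=p$. In the second case $\mu_A^*$ is the image of Haar measure on the primitive vectors of $\sO_A^m$, and its total mass is $\zeta_A(m)^{-1}$.

\begin{lemma}\label{formula_lemma}
For $x\in\sP_K$,
\begin{equation}\label{height_formula}
 \sH(x)=H(x)^mD_K^{-\frac{n-2}{2}}\prod_vi_v(x)^{-(n-2)}.
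\end{equation}
For a measurable function $f\geq0$ on $U(\bQ_v)$,
\begin{equation}\label{measure_formula}
 \int f\,d\omega_v=\sum_Aw(A)\int_{\bP^n(A)}f\,i_v^{\,n-2}\,d\mu_A.
\end{equation}
\end{lemma}

\begin{proof}
On $\widetilde U$, the Pl\"ucker metric on $L_{d-1}$ is $\iota_v^{-1}$ times the standard metric on $\sO(d-1,\dots,d-1)$. Hence the metric on $\sL$ is $\iota_v^{-(n-2)}$ times the standard anticanonical metric of $(\bP^n)^d$. In particular $\sH=H^m\prod_v\iota_v^{n-2}$.

Let $v=p$, and scale $x$ so that $x\sO_A=\sO_A$. The ring $R_x$ is semilocal, so $xR_x=uR_x$ with $u\in\sO_A^\times$. By Nakayama's lemma the entries of $\nu(x)$ span $u^{d-1}R_x$ over $\bZ_p$. Therefore
\[
 \iota_p(x)=|\Disc R_x|_p^{1/2}=|\Disc A|_p^{1/2}\,i_p(x)^{-1},
\]
which gives (\ref{height_formula}).

On $A^n$, the change from coordinates in an integral basis to the coordinates $y^\sigma$ has Jacobian of absolute value $|\Disc A|_p^{n/2}$. Thus $\omega_p$ pulls back to
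\[
 |\Disc A|_p^{n/2}\,\iota_p^{-(n-2)}\mu_A=|\Disc A|_p\,i_p^{\,n-2}\mu_A.
\]
At infinity the Jacobian is contained in the normalization of Haar measure. Now (\ref{measure_formula}) follows from (\ref{local_decomposition}).
\end{proof}

\subsection{Estimates for non-maximal orders}
We quote the following bound, which is also used in \cite{B10}.

\begin{theorem}[Brakenhoff \cite{Br}]\label{subring_theorem}
Let $\epsilon>0$. For a prime $p$ and $k\geq1$, the number of subrings of index $p^k$ in the ring of integers of a quintic field is
\[
 O_\epsilon\left(p^{\min\left(2k-2,\ (\frac{20}{11}+\epsilon)k\right)}\right),
\]
uniformly in $p$, $k$ and the field.
\end{theorem}

We also use two standard facts about the masses at $p$, see \cite{B07}. The unramified algebra attached to a conjugacy class $C\subset S_d$ has mass $|C|/d!$, and the ramified algebras have total mass $p^{-1}+O(p^{-2})$. A random permutation has one fixed point on average, so
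\begin{equation}\label{c_p}
 c_p:=\left(1-\frac1p\right)^2\sum_Aw(A)\frac{\zeta_A(1)}{\zeta_A(m)}=1+O(p^{-2}).
\end{equation}

\begin{lemma}\label{p_adic_lemma}
Uniformly in $p$ and $A$, with $R$ running over orders,
\[
 \sum_{R\subsetneq\sO_A}[\sO_A:R]^{-2+\frac1{30}}\ll p^{-3/2},\qquad\int_{i_p>1}i_p^{\,n-2}\,d\mu_A\ll p^{-3/2}.
\]
Consequently $\omega_p(\{i_p>1\})\ll p^{-3/2}$ and $(1-p^{-1})^2\omega_p(U(\bQ_p))=1+O(p^{-3/2})$.
\end{lemma}

\begin{proof}
Replacing $R$ by $R\times\bZ_p^{5-d}$ reduces the first bound to $d=5$. Every quintic \'etale $\bQ_p$-algebra is the completion of a quintic field, so Theorem \ref{subring_theorem} applies. The orders of index $p^k$ contribute $O(p^{-2+k/30})$ for $k\leq11$, and $O(p^{-k/7})$ for $k\geq12$. This proves the first bound.

If $x$ is primitive and $R_x=R$, then $x\in(uR)^m$ for some $u\in\sO_A^\times/R^\times$. The ring $R$ has at most $d$ maximal ideals, so
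\begin{equation}\label{unit_index}
 [\sO_A^\times:R^\times]\leq(1-p^{-1})^{-d}[\sO_A:R].
\end{equation}
Hence these $x$ have measure $O([\sO_A:R]^{-n})$, and the second bound follows from the first. The last assertions follow from (\ref{measure_formula}) and (\ref{c_p}).
\end{proof}

At the real place we deduce convergence from the $p$-adic case, by the usual method of resolution of singularities \cite{I}.

\begin{lemma}\label{real_lemma}
For each real algebra $A$ we have $\int_{\bP^n(A)}i_\infty^{\,n-2}\,d\mu_A<\infty$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal sheaf on $(\bP^n)^d$ generated by the coordinates of $\nu(x^1)\wedge\dots\wedge\nu(x^d)$. Locally, $\iota_v$ is comparable to the largest absolute value of a set of generators of $J$. Take an $S_d$-equivariant log resolution of $J$ over $\bQ$. For each geometric component $F$ of the resulting normal crossings divisor, let $a_F$ be the order of $J$ along $F$, and let $b_F$ be the order of the Jacobian.

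Choose a prime $p$ such that every $F$ is defined over $\bQ_p$ and has a $\bQ_p$-point on no other component. Any prime which splits completely in a suitable number field will do. By Lemma \ref{p_adic_lemma} for the algebra $\bQ_p^d$, the function $\iota_p^{-(n-2)}$ is integrable on $\bP^n(\bQ_p)^d$. Integrating near the chosen points shows that
\[
 \gamma_F:=b_F-(n-2)a_F>-1\qquad\text{for every }F.
\]

Twisting by $A$ gives a log resolution over $\bR$ on the Weil restriction of $\bP^n_A$, with the same numerical data. Near a real point, the pulled back integrand is comparable to a product of factors in independent coordinates. A real component gives a factor $|y|^{\gamma_F}$ with $y\in\bR$, and a conjugate pair gives a factor $|y|^{2\gamma_F}$ with $y\in\bC$. Each is locally integrable, and the set of real points is compact.
\end{proof}

Lemmas \ref{p_adic_lemma} and \ref{real_lemma} show that $0<\omega(V(\bA))<\infty$.

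\section{Background on fields of degree at most five}
This section determines the mean of $\kappa_K$ subject to local conditions. Three results are quoted. The first is due to Davenport and Heilbronn \cite{DH} for $d=3$ and to Bhargava \cite{B05}, \cite{B10} for $d=4,5$. See \cite{BSW} for this formulation.

\begin{theorem}\label{density_theorem}
Let $S$ be a finite set of places containing $\infty$, and fix an algebra $A_v$ for each $v\in S$. The number of $K\in\sF(X)$ with $K_v\cong A_v$ for all $v\in S$ is asymptotic to
\[
 \frac X2\,w(A_\infty)\prod_{p\in S}\left(1-\frac1p\right)w(A_p)\prod_{p\notin S}\left(\left(1-\frac1p\right)\sum_Aw(A)\right).
\]
\end{theorem}

By the \emph{type} of $p$ in $K$ we mean its Frobenius class if $p$ is unramified, and the symbol `ramified' otherwise. Give each type a probability proportional to the total mass of the algebras of that type. The next statement is a weak form of results in \cite{BTT} for $d=3$ and in \cite{EPW} for $d=4,5$.

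\begin{theorem}\label{uniform_theorem}
There are constants $c_1,c_2>0$ such that, for every square-free $q$, the proportion of $K\in\sF(X)$ with prescribed types at the primes dividing $q$ is the product of the probabilities of these types, with an error $O(q^{c_1}X^{-c_2})$.
\end{theorem}

\begin{theorem}[\cite{LTZ}, Theorem 1.1]\label{artin_theorem}
Let $\epsilon>0$. There is $c>0$ such that, for all but $O_\epsilon(Q^\epsilon)$ of the Galois $S_d$-extensions $\widetilde K/\bQ$ of absolute discriminant at most $Q$, each faithful irreducible representation $\rho$ of $S_d$ satisfies
\[
 \sum_{p\leq y}\operatorname{tr}\rho(\mathrm{Frob}_p)\ll_\epsilon y\exp\left(-c\sqrt{\log y}\right)\qquad\text{for }y\geq(\log|\Disc\widetilde K|)^{81\,d!/\epsilon}.
\]
\end{theorem}

We combine these by the familiar method of short Euler products, compare \cite{CK}.

\begin{lemma}\label{mean_lemma}
For each $v$ let $g_v$ be a function on the isomorphism classes of algebras $A$ over $\bQ_v$, with $g_p=1+O(p^{-2})$. Then
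\begin{multline*}
 \lim_{X\to\infty}\frac1X\sum_{K\in\sF(X)}\kappa_K\prod_vg_v(K_v)\\
 =\frac12\left(\sum_Aw(A)g_\infty(A)\right)\prod_p\left(\left(1-\frac1p\right)^2\sum_Aw(A)\zeta_A(1)g_p(A)\right).
\end{multline*}
In particular, $\sum_{K\in\sF(X)}\kappa_K\ll X$.
\end{lemma}

\begin{proof}
Put $\kappa_K(y)=\prod_{p\leq y}(1-p^{-1})\zeta_{K_p}(1)$, and write $\mathbb E$ for the average over $\sF(X)$. For fixed $y_0$, Theorem \ref{density_theorem} evaluates the limit with $\kappa_K$ and $\prod_pg_p$ both truncated at $y_0$. The result tends to the stated product as $y_0\to\infty$. Hence it suffices to prove that
\begin{equation}\label{mean_square}
 \limsup_{X\to\infty}\mathbb E\,|\kappa_K-\kappa_K(y_0)|^2\ll y_0^{-1/2}.
\end{equation}

The Galois closure of $K\in\sF(X)$ has absolute discriminant at most $X^{d!}$. Apply Theorem \ref{artin_theorem} to the standard representation, with $\epsilon=1/(2\cdot d!)$, and let $y=(\log X)^C$ with $C$ large. By partial summation, $\kappa_K=(1+o(1))\kappa_K(y)$ uniformly outside a set of $O(X^{1/2})$ fields. Here the ramified primes above $y$ change the logarithm by $O(y^{-1}\log X)$. The exceptional fields are negligible, since $\kappa_K\ll(\log X)^{d-1}$.

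Suppose that $u_p(K)=O(1/p)$ depends only on the type of $p$, and let $\overline u_p$ be its expected value. We claim that
\begin{equation}\label{independence}
 \mathbb E\prod_{p\leq y}(1+u_p(K))=\prod_{p\leq y}(1+\overline u_p)+o(1).
\end{equation}
Expand both sides as sums over square-free $q$. For a small fixed $\gamma>0$, the terms with $q\leq X^\gamma$ agree up to a total error $o(1)$, by Theorem \ref{uniform_theorem}. By Rankin's trick the other terms contribute at most
\[
 X^{-\gamma/\log y}\prod_{p\leq y}\left(1+O\big(p^{-1+1/\log y}\big)\right)\ll X^{-\gamma/\log y}(\log y)^{O(1)}=o(1).
\]
This proves the claim.

Now put
\[
 W_1=\prod_{\substack{y_0<p\leq y\\ p\nmid D_K}}\left(1-\frac1p\right)\zeta_{K_p}(1),\qquad W_2=\prod_{\substack{y_0<p\leq y\\ p\mid D_K}}\left(1-\frac1p\right)^{-d},
\]
so that $W_1W_2^{-1}\leq\kappa_K(y)/\kappa_K(y_0)\leq W_1W_2$. The standard character has mean zero, and $p$ ramifies with probability $O(1/p)$. Hence, for integers $|j|,|k|\leq4$, each local factor of $W_1^jW_2^k$ has expected value $1+O(p^{-2})$. By (\ref{independence}), $\mathbb E\,W_1^jW_2^k=1+O(1/y_0)+o(1)$. Expanding $(W_1W_2^{\pm1}-1)^4$ gives
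\[
 \mathbb E\left|\frac{\kappa_K(y)}{\kappa_K(y_0)}-1\right|^4\ll\frac1{y_0}+o(1).
\]
The same argument bounds $\mathbb E\,\kappa_K(y_0)^4$ and $\mathbb E\,\kappa_K(y)^4$ by a constant independent of $y_0$, once $X$ is large. Now (\ref{mean_square}) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{The average over ideal classes and units}
Fix $K\in\sF$. Let $\bT$ be the group of elements of $K_\infty^\times$ which have norm $1$ and are real and positive at every place. An order $R\subset\sO_K$ gives a lattice $|R^\times|\subset\bT$. Normalize Haar measure on $\bT$ so that this lattice has covolume $\Reg_R$. For each signature fix a box $\sC\subset\bT$ of measure $1$.

For $x\in K_\infty^m$ with $P(x)\neq0$, write $[x]$ for its image in $\bP^n(K_\infty)$, and put
\[
 t(x)=\left(\|x^\sigma\|_\infty P(x)^{-1/d}\right)_\sigma\in\bT.
\]
Writing $x=x_0(1,y)$ and integrating first over $x_0$ gives, for measurable $\Omega\subset\bP^n(K_\infty)$, measurable $\sC'\subset\bT$ and $Y>0$,
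\begin{equation}\label{volume_formula}
 \vol\{x:P(x)\leq Y,\ t(x)\in\sC',\ [x]\in\Omega\}=2^{r_1}(2\pi)^{r_2}\frac{Y^m}{m}\vol(\sC')\,\mu_{K_\infty}(\Omega).
\end{equation}

\begin{lemma}\label{unfolding_lemma}
Let $R$ be an order in $K$, and let $\Sigma\subset\bP^n(K)$ be a set of points for which $xR$ is invertible. With $I$ running over representatives for $\Pic R$,
\[
 \#\Sigma=\frac12\sum_I\int_{\bT/|R^\times|}\#\{x\in K^m:xR=I,\ [x]\in\Sigma,\ t(\tau x)\in\sC\}\,d\tau.
\]
\end{lemma}

\begin{proof}
A point of $\Sigma$ determines $I$, and its coordinate vectors with $xR=I$ form a single orbit of $R^\times$. The kernel of $R^\times\to\bT$ is $\{\pm1\}$. After unfolding, the orbit contributes $2\vol(\sC)=2$ to the integral.
\end{proof}

Call an $m$-tuple of vectors in $\bR^d$ \emph{spanning} if it spans $\bR^d$. We regard such a tuple as a $d\times m$ matrix. Let $\sG$ be the set of $g\in\GL_m(\bR)$ such that $g$ and $g^{-1}$ have operator norm at most $2$. In the next lemma, the implied constant depends on neither the set nor the lattice.

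\begin{lemma}\label{lattice_lemma}
Let $\sB$ be a set of spanning tuples, and let $\sB^+$ be a measurable set containing $\sB\sG$. For every lattice $\Lambda\subset\bR^d$,
\[
 \#(\Lambda^m\cap\sB)\ll\frac{\vol(\sB^+)}{\covol(\Lambda)^m}.
\]
\end{lemma}

\begin{proof}
For spanning $x$ put $\Delta(x)=\det(xx^t)^{1/2}$. Write $x=g(I_d\,|\,0)k$ with $g\in\GL_d(\bR)$ and $k$ orthogonal. Since $k\sG=\sG$ and $|\det g|=\Delta(x)$, the set $x\sG$ has volume $c\Delta(x)^m$ for a constant $c>0$. Also $\Delta(y)\asymp\Delta(x)$ for $y\in x\sG$. As $\sG=\sG^{-1}$, it follows that
\[
 \#(\Lambda^m\cap\sB)\ll\sum_{x\in\Lambda^m\cap\sB}\int_{x\sG}\frac{dy}{\Delta(y)^m}\leq\int_{y\in\sB^+,\ y\text{ spanning}}\frac{\#(\Lambda^m\cap y\sG)}{\Delta(y)^m}\,dy.
\]
The columns of an element of $y\sG$ lie in the image under $y$ of the ball of radius $2$. This is an ellipsoid of volume $O(\Delta(y))$. If $\Lambda^m\cap y\sG$ is non-empty, then the ellipsoid contains $d$ independent vectors of $\Lambda$. By Blichfeldt's inequality it then contains $O(\Delta(y)/\covol\Lambda)$ points of $\Lambda$. Hence the last integrand is $O(\covol(\Lambda)^{-m})$.
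\end{proof}

We can now prove the uniform version of Schanuel's theorem.

\begin{lemma}\label{schanuel_lemma}
Let $S$ be a finite set of places containing $\infty$. For each $v\in S$ fix an algebra $A_v$ and a set $\Omega_v\subset\bP^n(A_v)$. Assume that each $\Omega_p$ is open and closed, and that $\Omega_\infty$ consists of spanning points and has boundary of measure zero. Fix $\eta>0$. As $Y\to\infty$, uniformly over the fields $K\in\sF$ with $\sqrt{D_K}\leq Y^{1-\eta}$ and over isomorphisms $K_v\cong A_v$, $v\in S$,
\begin{multline*}
 \#\{x\in\bP^n(K):H(x)\leq Y,\ x\in\Omega_v\text{ for }v\in S\}\\
 =\frac{Y^m}{mD_K^{n/2}}\left(\kappa_K\prod_{v\in S}\mu^*_{A_v}(\Omega_v)\prod_{p\notin S}\zeta_{K_p}(m)^{-1}+o(1+\kappa_K)\right).
\end{multline*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{unfolding_lemma} with $R=\sO_K$. For an ideal $\fa$ and $\tau\in\bT$, put
\[
 \Lambda=(YN\fa)^{-1/d}\tau\fa,\qquad\sB=\{x\in K_\infty^m:0<P(x)\leq1,\ t(x)\in\sC,\ [x]\in\Omega_\infty\}.
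\]
The lattice $\Lambda$ has covolume $\sqrt{D_K}/Y$. The set $\sB$ is independent of $K$ and $Y$. It is bounded, has boundary of measure zero, and consists of spanning tuples.

The integrand in Lemma \ref{unfolding_lemma} is the number of $x\in\Lambda^m\cap\sB$ which generate $\Lambda$ over $\sO_K$ and whose underlying point lies in each $\Omega_p$. At the primes of $S$ these conditions define a union of cosets of $q\Lambda^m$, where $q$ is fixed, of density $\prod_{p\in S}\mu^*_{A_p}(\Omega_p)$. At the other primes we detect the condition by M\"obius inversion over ideals $\fe$ prime to $S$. By Lemma \ref{lattice_lemma}, the term $\fe$ is
\begin{equation}\label{trivial_bound}
 O\left(N\fe^{-m}\,Y^mD_K^{-m/2}\right)
\end{equation}
for every $\fa$ and $\tau$. The sum of $N\fe^{-m}$ over $N\fe>T$ is $O(1/T)$, uniformly in $K$.

Say that $(\fa,\tau)$ is \emph{good} if the last successive minimum of $\Lambda$ is at most $Y^{-\eta/(2d)}$. In that case, for $T$ fixed and $N\fe\leq T$, the lattice $q\fe\Lambda$ has a fundamental cell of diameter $o(1)$. The number of points of $\sB$ in each of its cosets is therefore given by a Riemann sum for $\vol(\sB)$. Letting $T\to\infty$ slowly, we find that the integrand is
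\begin{equation}\label{good_count}
 \frac{Y^m}{D_K^{m/2}}\left(\vol(\sB)\prod_{p\in S}\mu^*_{A_p}(\Omega_p)\prod_{p\notin S}\zeta_{K_p}(m)^{-1}+o(1)\right),
\end{equation}
uniformly over the good pairs.

Suppose that $(\fa,\tau)$ is not good. The trace dual of $\Lambda$ is $(YN\fa)^{1/d}\tau^{-1}\fa^{-1}\fd^{-1}$, where $\fd$ is the different. By the transference theorem there is a non-zero $\xi\in\fa^{-1}\fd^{-1}$ such that
\begin{equation}\label{short_vector}
 (YN\fa)^{1/d}\,|(\tau^{-1}\xi)^\sigma|\ll Y^{\eta/(2d)}\qquad\text{for all }\sigma.
\end{equation}
Multiplying over $\sigma$ shows that the integral ideal $\fb=\xi\fa\fd$ satisfies
\[
 N\fb\ll D_KY^{\eta/2-1}\leq\sqrt{D_K}\,Y^{-\eta/2}.
\]
There are $O(\sqrt{D_K}\,Y^{-\eta/2}(\log Y)^{d-1})$ such ideals, because the number of ideals of norm $k$ is at most the $d$-fold divisor function of $k$. Each $\fb$ determines the representative $\fa$, and determines $\xi$ up to a unit. For a given $\xi$, the $\tau\in\bT$ satisfying (\ref{short_vector}) form a simplex of diameter $O(\log Y)$ in logarithmic coordinates. Changing $\xi$ by a unit does not change the image of this simplex in $\bT/|\sO_K^\times|$. Thus the pairs which are not good have total measure
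\[
 O\left(\sqrt{D_K}\,Y^{-\eta/2}(\log Y)^{2d}\right)=o\left(\sqrt{D_K}\right).
\]
By (\ref{trivial_bound}), using the main term of (\ref{good_count}) for these pairs as well introduces an error $o(Y^mD_K^{-n/2})$.

The total measure of all pairs is $h_K\Reg_K$. The lemma now follows from (\ref{good_count}), (\ref{volume_formula}) and (\ref{class_number_formula}).
\end{proof}

\section{Points close to the boundary}
For $x\in\bP^n(K_\infty)$, measure the distance to the dependent configurations by
\[
 e(x)=\frac{\left\|\bigwedge_\sigma x^\sigma\right\|_\infty}{P(x)}\in[0,1].
\]
Thus $x$ is spanning if and only if $e(x)>0$. The following lemma holds for every field, with no relation assumed between $B$ and $D_K$.

\begin{lemma}\label{tail_lemma}
Let $K\in\sF$ and $B\geq1$. The number of $x\in\sP_K$ with $\sH(x)\leq B$ is $O(B\kappa_K/D_K)$, and it is zero unless $D_K\ll B^{2/3}$. For $T\geq1$, the number of these points with $M(x)>T$ or $e(x)\leq1/T$ is at most
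\[
 \varepsilon(T)\frac{B\kappa_K}{D_K},
\]
where $\varepsilon(T)$ is independent of $K$ and $B$ and tends to $0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $R$ be an order of index $M$. We first count the points with $R_x=R$ and $e(x)\leq1/T$. The second condition is empty when $T=1$. Define $Y$ by
\[
 Y^m=B\left(M\sqrt{D_K}\right)^{n-2}.
\]
By (\ref{height_formula}), the condition $\sH(x)\leq B$ says that $H(x)^m\leq Y^mi_\infty(x)^{n-2}$.

Apply Lemma \ref{unfolding_lemma} to $R$. The integrand is at most $\#(\Lambda^m\cap\sB_T)$, where
\begin{align*}
 \Lambda&=\big(YN(I\sO_K)\big)^{-1/d}\tau I,\\
 \sB_T&=\left\{x\text{ spanning}:P(x)^m\leq i_\infty(x)^{n-2},\ t(x)\in\sC,\ e(x)\leq1/T\right\}.
\end{align*}
Since $I$ is invertible, $\Lambda$ has covolume $M\sqrt{D_K}/Y$.

Right multiplication by an element of $\sG$ changes each of $\|x^\sigma\|_\infty$, $i_\infty(x)$ and $e(x)$ by a bounded factor. Indeed, it acts on $x^\sigma$, on $\bigwedge_\sigma\nu(x^\sigma)$ and on $\bigwedge_\sigma x^\sigma$ by linear maps which are bounded and have bounded inverses. Hence, by (\ref{volume_formula}), the set $\sB_T\sG$ is contained in a set of volume $O(\varepsilon_1(T))$, where
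\[
 \varepsilon_1(T)=\max_A\int_{e\leq C/T}i_\infty^{\,n-2}\,d\mu_A.
\]
Here $C$ is a constant and $A$ runs over the real algebras. By Lemma \ref{real_lemma}, $\varepsilon_1(T)$ is bounded and tends to $0$. Lemma \ref{lattice_lemma} gives
\begin{equation}\label{one_lattice}
 \#(\Lambda^m\cap\sB_T)\ll\varepsilon_1(T)\left(\frac{Y}{M\sqrt{D_K}}\right)^m=\frac{\varepsilon_1(T)B}{M^3D_K^{3/2}}.
\end{equation}
The left side is an integer. Taking $T=1$, we see that there are no points unless $D_K\ll B^{2/3}$.

By the class number formula for orders and (\ref{unit_index}), the total measure of the pairs $(I,\tau)$ is
\[
 |\Pic R|\Reg_R=h_K\Reg_K\prod_p[\sO_{K_p}^\times:R_p^\times]\ll\kappa_K\sqrt{D_K}\,M^{1+\frac1{60}}.
\]
Together with (\ref{one_lattice}), this shows that $R$ contributes
\[
 O\left(\varepsilon_1(T)\frac{B\kappa_K}{D_K}M^{-2+\frac1{60}}\right)
\]
points. An order is determined by its completions, so Lemma \ref{p_adic_lemma} gives $\sum_RM^{-2+1/30}\ll1$ uniformly in $K$. Summing over all $R$ with $T=1$ proves the first assertion. Summing over all $R$ with the given $T$ bounds the points with $e(x)\leq 1/T$. Summing over the $R$ of index greater than $T$, with no condition on $e(x)$, bounds those with $M(x)>T$. This proves the last assertion with $\varepsilon(T)\ll\varepsilon_1(T)+T^{-1/60}$.
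\end{proof}

Lemmas \ref{mean_lemma} and \ref{tail_lemma} give, for $1\leq X_1\leq X_2$,
\begin{equation}\label{window}
 \#\{z\in\sP:\sH(z)\leq B,\ X_1<D(z)\leq X_2\}\ll B\left(1+\log\frac{X_2}{X_1}\right).
\end{equation}

\section{Proof of Theorems \ref{main_theorem} and \ref{equidistribution_theorem}}
Let $S$ be a finite set of places containing $\infty$. For $x\in\sP_K$ define the truncated height
\[
 \sH_S(x)=H(x)^mD_K^{-\frac{n-2}2}\prod_{v\in S}i_v(x)^{-(n-2)}.
\]
By (\ref{height_formula}) we have $\sH_S\geq\sH$, with equality when all primes dividing $M(x)$ lie in $S$. Let $\omega_S$ be the product of the factors of (\ref{tamagawa}) at the places in $S$.

\begin{lemma}\label{truncated_lemma}
Let $f$ be continuous and of compact support on $U^\circ(\bR)\times\prod_{p\in S}U(\bQ_p)$, and let $0<\lambda\leq\frac23$. With $c_p$ as in (\ref{c_p}),
\[
 \lim_{B\to\infty}\frac1{B\log B}\sum_{\substack{z\in\sP\\ \sH_S(z)\leq B,\ D(z)\leq B^\lambda}}f(z)=\frac{\lambda}{2m}\prod_{p\notin S}c_p\int f\,d\omega_S.
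\]
\end{lemma}

\begin{proof}
Fix $0<\eta<\lambda$. By (\ref{window}), the points with $B^{\lambda-\eta}<D(z)\leq B^\lambda$ contribute $O_f(\eta B\log B+B)$.

Suppose that $D_K\leq B^{\lambda-\eta}$. There are finitely many possibilities for $(K_v)_{v\in S}$. For each of them, pull $f$ back to $\prod_{v\in S}\bP^n(K_v)$ and extend it by zero. The functions $i_v$ are continuous and bounded near its support. Cover the support by finitely many disjoint sets $\prod_v\Omega_v$ as in Lemma \ref{schanuel_lemma}, on each of which the $i_p$ are constant, and $f$ and $i_\infty$ vary by as little as we please. The points of $\bP^n(K)$ in these sets are spanning, so they lie in $\sP_K$.

On each set, the condition $\sH_S(x)\leq B$ lies between two conditions $H(x)\leq Y$, with $Y^m$ as close as we please in ratio to
\[
 BD_K^{\frac{n-2}2}\prod_{v\in S}i_v^{\,n-2}.
\]
These $Y$ satisfy
\[
 B^{1/m}\ll Y\ll B^{1/3},\qquad\left(\frac Y{\sqrt{D_K}}\right)^m\gg\frac{B}{D_K^{3/2}}\geq B^{3\eta/2},
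\]
with constants depending on $f$. Thus Lemma \ref{schanuel_lemma} applies for large $B$, with $\eta/m$ in place of $\eta$. Summing over the sets and refining the cover gives, uniformly in $K$,
\[
 \sum_{\substack{x\in\sP_K\\ \sH_S(x)\leq B}}f(x)=\frac{B}{mD_K}\big(\kappa_K\fS(K)+o(1+\kappa_K)\big),
\]
where
\[
 \fS(K)=\prod_{p\notin S}\zeta_{K_p}(m)^{-1}\int f\prod_{v\in S}i_v^{\,n-2}\,d\mu^*_{K_v}.
\]

The integral depends only on $(K_v)_{v\in S}$, so $\fS$ is a finite linear combination of products as in Lemma \ref{mean_lemma}. The factor $\zeta_A(1)$ in that lemma converts $\mu_A^*$ into $\mu_A$. By (\ref{measure_formula}) and (\ref{c_p}),
\[
 \sum_{K\in\sF(X)}\kappa_K\fS(K)=\frac X2\prod_{p\notin S}c_p\int f\,d\omega_S+o(X).
\]
By partial summation, the fields with $D_K\leq B^{\lambda-\eta}$ contribute
\[
 \left(\frac{\lambda-\eta}{2m}\prod_{p\notin S}c_p\int f\,d\omega_S+o(1)\right)B\log B.
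\]
The lemma follows on letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equidistribution_theorem}]
First take the reference metric. By Lemma \ref{tail_lemma} and (\ref{window}) there are $O(B\log B)$ points of $\sP$ of height at most $B$. By uniform approximation and linearity, we may therefore assume that $0\leq f\leq1$ and that $f$ depends on finitely many places.

Let $T$ be large, and let $S$ consist of $\infty$ and the primes $p\leq T$. Choose a continuous function $\phi_T:[0,1]\to[0,1]$ which vanishes on $[0,\frac1{2T}]$ and equals $1$ on $[\frac1T,1]$. Put
\[
 \chi_T=\phi_T(e)\prod_{p\leq T}\mathbf 1_{\{i_p\leq T\}}.
\]
The set on which $i_p\leq T$ is open and closed in each $\bP^n(A)$, so Lemma \ref{truncated_lemma} applies to $f\chi_T$.

If $M(z)\leq T$ and $e(z)>1/T$, then $\chi_T(z)=1$ and $\sH_S(z)=\sH(z)$. Hence, with both sums taken over $z\in\sP$ with $D(z)\leq B^\lambda$, Lemmas \ref{tail_lemma} and \ref{mean_lemma} give
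\[
 0\leq\sum_{\sH(z)\leq B}f(z)-\sum_{\sH_S(z)\leq B}f(z)\chi_T(z)\ll\varepsilon(T)B\log B.
\]
As $T\to\infty$ we have $\prod_{p>T}c_p\to1$. By Lemmas \ref{p_adic_lemma} and \ref{real_lemma} and dominated convergence,
\[
 \omega_\infty(\{e\leq1/T\})+\sum_p\omega_p(\{i_p>T\})\to0,
\]
and so $\int f\chi_T\,d\omega_S\to\int f\,d\omega$. Letting $B\to\infty$ and then $T\to\infty$ proves the theorem for the reference metric.

Any other adelic metric has height $\psi\sH$ and Tamagawa measure $\psi^{-1}\omega$, for a continuous positive function $\psi$ on the compact space $V(\bA)$. As in \cite{P95}, use a partition of unity to write $f\geq 0$ as a sum of non-negative functions on whose supports $\psi$ is nearly constant. For each summand, the condition $\psi\sH\leq B$ lies between two conditions $\sH\leq B/c$ with nearly equal constants $c$. By (\ref{window}), replacing the bound $B^\lambda$ on the discriminant by $(B/c)^\lambda$ changes the sum by $O(B)$. Applying the case already proved and refining the partition gives the limit $\frac\lambda{2m}\int f\psi^{-1}d\omega$, as required.
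\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
It was shown in Section 2 that $V(\bQ)\setminus\sP$ is thin and that $0<\omega(V(\bA))<\infty$. Any two of the heights are within a bounded factor of each other. Hence, by Lemma \ref{tail_lemma} and (\ref{window}), only $O(B)$ points of $\sP$ with $\sH(z)\leq B$ have $D(z)>B^{2/3}$. The asymptotic formula now follows from Theorem \ref{equidistribution_theorem} with $f=1$ and $\lambda=\frac23$.
\end{proof}

\end{document}
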